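\documentclass[a4paper,12pt,leqno]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\Max{\operatorname{Max}}
\newcommand\Prim{\operatorname{Prim}}
\newcommand\Id{\operatorname{Id}}
\newcommand\dom{\operatorname{dom}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\sys{\mathcal S}
\newcommand\Otwo{\mathcal O_2}
\newcommand\norm[1]{\| #1\|}
\newcommand\st{\mid}

\begin{document}

\title{Locales and primitive spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inverse problem for ideal lattices of C*-algebras, with no separability assumption. To a system $\sys$ of binary constraints we attach a compact, locally compact, sober $T_1$ space $X$, and we prove that $X$ is the primitive spectrum of a C*-algebra if and only if $\sys$ has a faithful solution by projections on a Hilbert space. The solution is extracted from a semiopen map of quantales $\Max A\to\Omega(X)$. It follows that some distributive algebraic lattice with $\aleph_2$ compact elements is not the lattice of closed ideals of any C*-algebra. The number of compact elements is optimal, and no algorithm decides which of the spaces $X$ are realized. We also obtain a C*-algebra whose primitive spectrum is not that of any exact C*-algebra, and a subhomogeneous C*-algebra whose primitive spectrum is not the quasi-orbit space of any \'etale groupoid with locally compact Hausdorff unit space.
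\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The closed two-sided ideals of a C*-algebra $A$ form a distributive continuous lattice $I(A)$~\cite{CLD}, and by Hofmann--Lawson duality~\cite{HL} such lattices are precisely the topologies of locally compact sober spaces. The inverse problem asks whether every one of them is of the form $I(A)$, and a companion question is whether nuclear C*-algebras account for all those that are. Gelfand duality deals with Hausdorff spaces. Bratteli and Elliott~\cite{BE} showed that AF algebras realize all the distributive algebraic lattices with countably many compact elements (see also~\cite{GoW}). Harnisch and Kirchberg~\cite{HK} posed the second countable case of the problem and, using~\cite{KR}, characterized the spectra of separable nuclear C*-algebras as the sober spaces that receive a suitably open and surjective map from a locally compact Polish space. Ioffe and Kirchberg announced that all the coherent second countable examples occur~\cite{IK}. On the negative side, there are distributive algebraic lattices which are not the lattice of all the two-sided ideals of a von Neumann regular ring~\cite{W98}, or indeed of any ring~\cite{RTW}. Those results do not concern closed ideals, and we know of no earlier obstruction that applies to arbitrary C*-algebras.

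Here we answer both questions, in their unrestricted form, in the negative. We use the language of Resende's description~\cite{Re} of a C*-algebra fibered over a base as a map of quantales $p:\Max A\to\Omega(G)$, together with his identification of the open support of a section with a left adjoint of $p^*$ \cite[\S4.1]{Re}. He also shows \cite[\S4.3]{Re} that doubled points of the base, as in the line with two origins, can prevent this description from working. We take as base a space with many multiple points, arranged so that the way they are approached encodes a system of constraints. A semiopen surjection onto such a space yields a continuous field of C*-algebras in which each constraint is satisfied in a fiber of its own, and if the base is large enough the constraints are forced to be satisfied simultaneously.

Two ideas are borrowed from other work. The last step relies on free sets for set mappings, a method introduced into representation problems for lattices by Wehrung~\cite{W98}, and our spaces are close in spirit to the condensates of Gillibert and Wehrung~\cite{GiW}. The constraints are those of quantum contextuality and nonlocal games~\cite{Sp,KS,AB,CLS}. The Kochen--Specker theorem has previously been used in order to rule out functorial notions of noncommutative spectrum~\cite{Rey,vdBH}, whereas the obstructions below concern single spaces.

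\paragraph{Overview.}

Section~\ref{sec:prelim} fixes terminology for maps of quantales and constraint systems. In section~\ref{sec:spaces} we construct a space $X(\sys,\kappa)$ from a system $\sys$ and an infinite cardinal $\kappa$, and we show that each faithful solution of $\sys$ gives a C*-algebra with that primitive spectrum (Theorem~\ref{thm:sections}). Section~\ref{sec:maps} contains the converse for $\kappa\ge\aleph_2$, and hence the main result (Theorem~\ref{thm:main}).

In section~\ref{sec:locales} we apply this to a system with three variables, obtaining a compact sober $T_1$ space, with $\aleph_2$ points and a basis of $\aleph_2$ compact open sets, which is not a primitive spectrum (Theorem~\ref{thm:counter}). By contrast, every distributive algebraic lattice with at most $\aleph_1$ compact elements is realized by a nuclear C*-algebra (Theorem~\ref{thm:alephone}). For finite systems the realizability of $X(\sys,\aleph_2)$ is algorithmically undecidable (Theorem~\ref{thm:undecidable}).

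Section~\ref{sec:models} concerns spaces that are realized, but not by well behaved algebras. The necessary condition of~\cite{KR,HK} fails for nonseparable nuclear algebras, even subhomogeneous ones (Theorem~\ref{thm:groupoids}). Moreover, the topology of the primitive spectrum can force any prescribed C*-algebra to appear inside a quotient, and in particular it can exclude exactness (Theorem~\ref{thm:universal}). Granting the recently announced negative solution of Kirchberg's embedding problem~\cite{OAI}, exactness can be excluded already with $\aleph_2$ points (Theorem~\ref{thm:KEP}); no other result depends on that announcement. The second countable case of the inverse problem is not addressed in this paper.

\section{Preliminaries}\label{sec:prelim}

This section collects the notions needed for stating the main theorem. Ideals of C*-algebras are closed and two-sided, unital C*-algebras are nonzero, and compact spaces need not be Hausdorff. Our general references for C*-algebras are~\cite{Ped,BO}.

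\subsection{Ideals and quantales}

\paragraph{Locales of ideals.}

We write $\Omega(X)$ for the topology of a space $X$, so that $I(A)\cong\Omega(\Prim A)$. If $X$ is sober and $T_1$, any isomorphism $I(A)\cong\Omega(X)$ comes from a homeomorphism $\Prim A\cong X$. Indeed, primitive ideals are prime, the prime elements of $\Omega(X)$ are the complements of points, and these correspond to maximal ideals, which are primitive. If $X$ has a basis of compact open sets then $\Omega(X)$ is a distributive algebraic lattice, whose compact elements are the compact open sets.

\paragraph{Maps.}

We follow \cite[\S2]{Re}. The quantale $\Max A$ consists of the closed linear subspaces of $A$, the product of two subspaces being the closed span of their pointwise product. A \emph{map} $p:\Max A\to\Omega(X)$ is a function $p^*:\Omega(X)\to\Max A$ which preserves joins, has self-adjoint values, and satisfies $p^*(U\cap U')=p^*(U)p^*(U')$. It is a \emph{surjection} if $p^*$ is injective, and it is \emph{semiopen} if $p^*$ has a left adjoint $p_!$, which means that $p^*$ preserves all meets. In the latter case we have, for all $a\in A$,
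\begin{equation}\label{eq:adj}
a\in p^*(U)\iff p_!(\CC a)\subset U\;,
\end{equation}
so $p_!(\CC a)$ plays the role of the open support of $a$. The same terminology is used for maps of locales.

We only consider maps such that $p^*(X)=A$, a condition which is automatic for semiopen maps. Then each $p^*(U)$ is an ideal and $p^*$ preserves finite meets. Any isomorphism $\Omega(X)\cong I(A)$ defines a semiopen surjection, because $I(A)$ is closed under joins and meets in $\Max A$.

\paragraph{Two reductions.}

Both of the following facts are well known. The first uses the scaling elements of Blackadar and Cuntz~\cite{BC}.

\begin{lemma}\label{lem:unital}
Let $A$ be a nonzero C*-algebra with $\Prim A$ compact. There is a unital C*-algebra $A'\subset A\otimes\Otwo$ such that $I(A')\cong I(A)$. In particular, $A'$ is exact if $A$ is.
\end{lemma}

\begin{proof}
Since $\Otwo$ is simple and nuclear we have $I(A\otimes\Otwo)\cong I(A)$, so it suffices to find a full projection in $A\otimes\Otwo$. By compactness there are $a\in A_+$ and $\epsilon>0$ such that $c=(a-2\epsilon)_+$ is full in $A$. Let $h=\chi(a)$, where $\chi:[0,\infty)\to[0,1]$ is continuous, vanishes on $[0,\epsilon]$, and equals $1$ on $[2\epsilon,\infty)$. Then $hc=c$. Also, $h$ is of the form $(b-\epsilon)_+$ with $b\in A_+$, so fullness of $c$ allows us to write $h=\sum_{k=1}^n x_k^*c^2x_k$. Choose isometries $s_0,\ldots,s_n\in\Otwo$ with orthogonal ranges and let
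\[
y=\sum_{k=1}^n cx_k\otimes s_k\;.
\]
We have $y^*y=h\otimes 1$ and $(h\otimes 1)y=y$, so $u=y+(1-h\otimes 1)^{1/2}$ is an isometry in the unitization, and $e=1-uu^*$ is a projection in $A\otimes\Otwo$. Since $u^*(c\otimes s_0)=0$ we obtain $e(c\otimes s_0)=c\otimes s_0$, and thus $e$ is full.
\end{proof}

\begin{lemma}\label{lem:amplify}
Let $H$ be an infinite dimensional Hilbert space. Every nonzero quotient of $B(H)$ contains a unital copy of $B(H)$. Hence, every unital C*-algebra embeds unitally into a simple one.
\end{lemma}

\begin{proof}
Identify $H$ with $H\otimes H$. If $d\in B(H)$ and $d\xi\neq 0$ then $d\otimes 1$ is bounded below on $\xi\otimes H$, so $x(d\otimes 1)y=1$ for some $x$ and $y$. Therefore $B(H)\otimes 1$ meets every proper ideal trivially. For the last assertion take the quotient by a maximal ideal.
\end{proof}

\subsection{Constraint systems}

\paragraph{Systems.}

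A \emph{system} $\sys$ consists of a nonempty set $V$ of \emph{variables}, a finite set $S_v$ for each $v\in V$, a collection of two-element subsets of $V$ called \emph{edges}, and a subset $S_C\subset\prod_{v\in C}S_v$ for each edge $C$. By a \emph{context} we mean either an edge or a singleton $\{v\}$, and we identify $S_{\{v\}}$ with $S_v$. So the elements of $S_C$ are always functions with domain $C$. The system is \emph{finite} if $V$ is. It is \emph{reduced} if each $S_v$ is nonempty and the projections $S_C\to S_v$, for $v\in C$, are surjective. For nonempty $W\subset V$ we write $\sys\vert_W$ for the system obtained by keeping only the contexts contained in $W$.

\paragraph{Solutions.}

To each context $C$ we associate a finite set $R_C$ of polynomials in noncommuting indeterminates $y_{v,i}$, where $i\in S_v$. The set $R_{\{v\}}$ consists of
\[
y_{v,i}^2-y_{v,i}\quad(i\in S_v)\qquad\textrm{and}\qquad 1-\sum_{i\in S_v}y_{v,i}\;.
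\]
If $C=\{v,w\}$ is an edge, $R_C$ consists of all the commutators $[y_{v,i},y_{w,j}]$ and of the products $y_{v,i}y_{w,j}$ with $(i,j)\notin S_C$.

A \emph{solution} of $\sys$ in a unital C*-algebra is a family $q=(q_{v,i})$ of positive contractions at which all these polynomials vanish. Thus each variable is assigned a partition of unity by projections. For $s\in S_C$ we put
\[
q_s=\prod_{v\in C}q_{v,s(v)}\;,
\]
and we say that $q$ is \emph{faithful} if all the projections $q_s$ are nonzero. Any solution becomes a faithful solution of a reduced system once the elements $s$ with $q_s=0$ are discarded.

Let $W\subset V$ be finite and $\epsilon>0$. A \emph{$(W,\epsilon)$-solution} is a family of positive contractions $q_{v,i}$, with $v\in W$, at which the polynomials in $R_C$ have norm less than $\epsilon$ for all contexts $C\subset W$. It is \emph{faithful} if in addition $\norm{q_s}>1-\epsilon$ for all such $C$ and all $s\in S_C$. (This norm does not depend on the order of the factors.)

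\begin{lemma}\label{lem:ultra}
Suppose that for each finite nonempty $W\subset V$ and each $n\ge 1$ there is a $(W,1/n)$-solution in a unital C*-algebra $B_{W,n}$. Then $\sys$ has a solution in an ultraproduct of these algebras, which is faithful if all the given ones are.
\end{lemma}

\begin{proof}
Extend each family by zero outside $W$, and use an ultrafilter that contains the final segments of the directed set of pairs $(W,n)$.
\end{proof}

\begin{example}\label{exm:triangle}
Specker's triangle $\triangle$~\cite{Sp} has $V=\{1,2,3\}$ and $S_v=\{+,-\}$. Every pair $C$ is an edge, with $S_C=\{(+,-),(-,+)\}$. This system is reduced. It has no solution, for the unitaries $u_v=q_{v,+}-q_{v,-}$ would satisfy $u_1=-u_2=u_3=-u_1$.
\end{example}

\begin{example}\label{exm:taut}
Let $D$ be a unital C*-algebra. The variables of the system $\sys(D)$ are the finite sets $v$ of nonzero projections of $D$ with sum $1$, and $S_v=v$. Two distinct variables form an edge $C$ if they commute, and then $S_C$ consists of the pairs with nonzero product. This system is reduced, and $q_{v,i}=i$ is a faithful solution in $D$. The same holds for each $\sys(D)\vert_W$.
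\end{example}

\begin{lemma}\label{lem:additive}
If $\sys(D)$ has a solution $q$ in $B$, there is a function $\phi$ from the projections of $D$ to those of $B$ such that $\phi(1)=1$ and $\phi(e+e')=\phi(e)+\phi(e')$ whenever $ee'=0$.
\end{lemma}

\begin{proof}
Put $\phi(0)=0$, $\phi(1)=1$, and otherwise $\phi(e)=q_{\{e,1-e\},e}$. We claim that $\phi(e)=\sum_{i\in v'}q_{v,i}$ whenever $e$ is the sum of a subset $v'$ of a variable $v$. This is clear if $e\in\{0,1\}$ or $v=\{e,1-e\}$. In the remaining cases $v$ and $\{e,1-e\}$ form an edge, so $q_{v,i}\phi(e)$ equals $q_{v,i}$ if $i\in v'$ and $0$ if $i\notin v'$. Summing over $i$ proves the claim. Additivity follows by letting $v$ consist of the nonzero elements among $e$, $e'$, and $1-e-e'$.
\end{proof}

\section{Systems versus spaces}\label{sec:spaces}

In this section and the next, $\sys$ is a fixed reduced system and $\kappa$ is an infinite cardinal.

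\subsection{The space of a system}

\paragraph{The base.}

Let $\kappa\cup\{\infty\}$ be the one-point compactification of the discrete space $\kappa$, and let
\[
T=(\kappa\cup\{\infty\})^V\;.
\]
This is a compact Hausdorff space with a basis of clopen sets. For $t\in T$ we write $\dom t=\{v\in V\st t(v)\neq\infty\}$, and for $v\in V$ and $\xi\in\kappa$ we write $T(v,\xi)$ for the clopen set $\{t\st t(v)=\xi\}$. Let $T^\circ$ be the set of those $t$ whose domain is neither empty nor a context. A subset of $V$ is of this kind if and only if it contains a set with two or three elements which is not a context, so $T^\circ$ is open.

\paragraph{Multiple points.}

The space $X=X(\sys,\kappa)$ consists of the pairs $(t,s)$ such that $t\in T$ and
\begin{itemize}
\item $s\in S_{\dom t}$, if $\dom t$ is a context;
\item $s$ is the empty function $\emptyset$, otherwise.
\end{itemize}
Let $\rho:X\to T$ be the projection, and let $X_t=\rho^{-1}(\{t\})$. We give $X$ the coarsest topology that makes $\rho$ continuous and contains the sets
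\[
O(v,\xi,i)=\bigl\{(t,s)\in X\st t(v)=\xi,\textrm{ and either }s=\emptyset\textrm{ or }s(v)=i\bigr\}
\]
for $v\in V$, $\xi\in\kappa$, and $i\in S_v$. Note that
\begin{equation}\label{eq:cover}
\rho^{-1}\bigl(T(v,\xi)\bigr)=\bigcup_{i\in S_v}O(v,\xi,i)\;.
\end{equation}
Given $x=(t,s)\in X$ and a clopen neighborhood $N$ of $t$, define
\[
U(x,N)=\rho^{-1}(N)\cap\bigcap_{v\in\dom s}O\bigl(v,t(v),s(v)\bigr)\;.
\]

\begin{lemma}\label{lem:space}
The sets $U(x,N)$ are compact and open, and they form a local basis at $x$. The map $\rho$ is an open surjection with finite discrete fibers, and $X$ is compact, sober, and $T_1$. If $\sys$ is finite then $X$ has $\kappa$ points and $\kappa$ compact open sets.
\end{lemma}

\begin{proof}
Let $x=(t,s)\in O(v,\xi,i)$. If $s\neq\emptyset$ then $O(v,\xi,i)$ contains every $U(x,N)$. If $s=\emptyset$ then $t\in T^\circ$, and $O(v,\xi,i)$ contains $U(x,N)$ whenever $N\subset T^\circ\cap T(v,\xi)$. Hence, the open sets $U(x,N)$ form a local basis at $x$. Since $\sys$ is reduced we have
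\[
\rho\bigl(U(x,N)\bigr)=N\cap\bigcap_{v\in\dom s}T\bigl(v,t(v)\bigr)\;.
\]
This set is clopen, so $\rho$ is open, and it is clearly surjective.

Let us prove that $U=U(x,N)$ is compact. Fix $t'\in\rho(U)$ and let $y_1,\ldots,y_m$ be the points of $U\cap X_{t'}$. We claim that all sufficiently small clopen neighborhoods $N'$ of $t'$ satisfy
\begin{equation}\label{eq:tube}
U\cap\rho^{-1}(N')\subset U(y_1,N')\cup\ldots\cup U(y_m,N')\;.
\end{equation}
If $\dom t'$ is not a context the right hand side is $\rho^{-1}(N')$. If $\dom t'$ is a context $C$, take $N'$ so small that its elements agree with $t'$ on $C$, and let $(t'',s'')\in U\cap\rho^{-1}(N')$. If $s''=\emptyset$ this point belongs to every $U(y_k,N')$. Otherwise $s''$ extends $s$ and $\dom s\subset C\subset\dom s''$, so $(t',s''\vert_C)$ is one of the points $y_k$, and $(t'',s'')\in U(y_k,N')$. This proves \eqref{eq:tube}. Given an open cover of $U$, it follows that each $t'\in\rho(U)$ has a neighborhood $N'$ such that finitely many members cover $U\cap\rho^{-1}(N')$. Since $\rho(U)$ is compact, so is $U$. In particular $X$ is compact, as we see by taking $\dom t=\emptyset$ and $N=T$.

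Each fiber $X_t$ is closed and finite, and it is discrete because $U(x,T)\cap X_t=\{x\}$ for $x\in X_t$. So $X$ is $T_1$. An irreducible closed set lies in a single fiber because $T$ is Hausdorff, and therefore it is a singleton. So $X$ is sober. Finally, if $V$ is finite then $T$ has $\kappa$ points and $\kappa$ clopen sets, and each compact open set of $X$ is a finite union of sets $U(x,N)$.
\end{proof}

\subsection{Solutions as algebras of sections}

\begin{theorem}\label{thm:sections}
Suppose that $\sys$ has a faithful solution $q$ in a simple unital C*-algebra $D$. Then there is a unital sub-C*-algebra $A\subset C(T,D)$ such that $\Prim A\cong X(\sys,\kappa)$.
\end{theorem}

\begin{proof}
Put $q_\emptyset=1$. Define unital subalgebras $D_W\subset D$, for $W\subset V$, by
\[
D_W=\left\{\begin{array}{ll}
\CC 1&\textrm{if }W=\emptyset\;,\\
\operatorname{span}\{q_s\st s\in S_W\}&\textrm{if $W$ is a context}\;,\\
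D&\textrm{otherwise}\;.
\end{array}\right.
\]
These increase with $W$, and for a context $W$ the projections $q_s$ are nonzero and pairwise orthogonal. Let
\[
A=\{f\in C(T,D)\st f(t)\in D_{\dom t}\textrm{ for all }t\in T\}\;.
\]
Evaluation at $t$ maps $A$ onto $D_{\dom t}$. Indeed, there is a finite $W\subset\dom t$ with $D_W=D_{\dom t}$, and if $N$ is the clopen set of points that agree with $t$ on $W$ then $1_Nd\in A$ for all $d\in D_W$.

An irreducible representation of $A$ restricts on the central subalgebra $C(T)$ to evaluation at some $t$. It vanishes on every $f$ such that $f(t)=0$, because such an $f$ is a limit of functions $1_{T\setminus N}f$ with $N$ a clopen neighborhood of $t$. So it factors through $D_{\dom t}$. Hence, $X$ is in bijection with $\Prim A$, the point $(t,s)$ corresponding to the ideal $\{f\st f(t)q_s=0\}$. The Jacobson topology is generated by the sets
\[
\sigma(f)=\{(t,s)\in X\st f(t)q_s\neq 0\}\qquad(f\in A)\;.
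\]
It contains the topology of $X$, since $\sigma(1_N)=\rho^{-1}(N)$ for clopen $N$, and $\sigma(1_{T(v,\xi)}q_{v,i})=O(v,\xi,i)$.

It remains to be seen that each $\sigma(f)$ is open in $X$. Let $x=(t,s)\in\sigma(f)$. For small $N$, and all $(t',s')\in U(x,N)$, we have
\begin{equation}\label{eq:lsc}
\norm{f(t)q_{s'}}\ge\norm{f(t)q_s}\;.
\end{equation}
If $t\in T^\circ$ this is because we may take $N\subset T^\circ$, so that $s'=s$. If $t\notin T^\circ$ it is because $f(t)q_s$ is a scalar multiple of $q_s$, while $q_{s'}$ is either $1$ or a nonzero subprojection of $q_s$. Shrinking $N$ until $\norm{f(t')-f(t)}<\norm{f(t)q_s}$ for all $t'\in N$, we conclude from \eqref{eq:lsc} that $U(x,N)\subset\sigma(f)$.
\end{proof}

\section{Semiopen maps versus solutions}\label{sec:maps}

We now recover solutions from C*-algebras. Let $X=X(\sys,\kappa)$. Until section~\ref{subsec:main} we fix a unital C*-algebra $A$ and a surjection
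\[
p:\Max A\to\Omega(X)\;.
\]

\subsection{Fibers}

For each $t\in T$ let $J_t=p^*(X\setminus X_t)$ and $A_t=A/J_t$. The fiber $A_t$ is nonzero because $p^*$ is injective. We write $\norm a_t$ for the norm of the image of $a$ in $A_t$. The following is a version of the familiar relation between open maps and continuous fields~\cite{Lee}.

\begin{lemma}\label{lem:cont}
For each $a\in A$ the function $t\mapsto\norm a_t$ is upper semicontinuous. If $p$ is semiopen it is continuous.
\end{lemma}

\begin{proof}
If $N\subset T$ is clopen then $p^*(\rho^{-1}(N))$ is a complemented ideal, so it equals $z_NA$ for a central projection $z_N$. Since $p^*$ preserves joins, $J_t$ is the closure of the directed union of the ideals $(1-z_N)A$ with $t\in N$. Hence,
\[
\norm a_t=\inf_{N\ni t}\norm{z_Na}\;,
\]
which is upper semicontinuous in $t$. Now assume that $p$ is semiopen, let $\lambda\ge 0$, and put $b=(|a|-\lambda)_+$. We have $\norm a_t\le\lambda$ if and only if $b\in J_t$, so \eqref{eq:adj} gives
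\[
\{t\in T\st\norm a_t>\lambda\}=\rho\bigl(p_!(\CC b)\bigr)\;.
\]
This set is open because $\rho$ is an open map.
\end{proof}

By \eqref{eq:cover} the projection $z_{T(v,\xi)}$ belongs to the sum of the ideals $p^*(O(v,\xi,i))$. A positive element of a finite sum of ideals is a sum of positive elements of those ideals, so we can choose, once and for all, positive contractions
\[
b_{v,\xi,i}\in p^*\bigl(O(v,\xi,i)\bigr)\qquad\textrm{such that}\qquad\sum_{i\in S_v}b_{v,\xi,i}=z_{T(v,\xi)}\;.
\]
For $t\in T$ and $v\in\dom t$ let $q^t_{v,i}$ be the image of $b_{v,t(v),i}$ in $A_t$.

\begin{lemma}\label{lem:local}
Let $r\in T$ be such that $C=\dom r$ is a context. Then the polynomials in $R_C$ vanish at $q^r$, and $\norm{q^r_s}=1$ for all $s\in S_C$.
\end{lemma}

\begin{proof}
To each subset $Y$ of the finite set $X_r$ assign the ideal
\[
p^*\bigl(Y\cup(X\setminus X_r)\bigr)/J_r\subset A_r\;.
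\]
This is an injective homomorphism of bounded lattices. So the singletons $\{(r,s)\}$ correspond to nonzero central projections $z_s\in A_r$ which are pairwise orthogonal and have sum $1$. The image in $A_r$ of an ideal $p^*(U)$ is the ideal assigned to $U\cap X_r$. Hence, for $v\in C$, the element $q^r_{v,i}$ belongs to the direct summand $\bigoplus_{s(v)=i}z_sA_r$. Since $\sum_iq^r_{v,i}=1$, it follows that
\[
q^r_{v,i}=\sum_{s\in S_C,\ s(v)=i}z_s\;.
\]
Both assertions are now immediate.
\end{proof}

\subsection{Simultaneous solutions}

We say that $\kappa$ is \emph{large for $\sys$} if it satisfies the conclusion of Lemma~\ref{lem:freelarge} for $\lambda=\max(|V|,\aleph_0)$. Such cardinals always exist, and the condition does not involve $A$ or $p$.

\begin{theorem}\label{thm:extract}
The following properties hold:
\begin{enumerate}
\item\label{ex1} If $\kappa\ge\aleph_2$ then, for each finite nonempty $W\subset V$ and each $\epsilon>0$, some fiber $A_t$ contains a $(W,\epsilon)$-solution. This can be taken to be faithful if $p$ is semiopen.
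\item\label{ex2} If $\kappa$ is large for $\sys$ then some fiber $A_t$ with $\dom t=V$ contains a solution of $\sys$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $r\in T$ be such that $C=\dom r$ is a context, and let $\epsilon>0$. As $t$ ranges over the points that agree with $r$ on $C$, the elements $q^t_{v,i}$ with $v\in C$ are the images of the fixed elements $b_{v,r(v),i}$. By Lemma~\ref{lem:cont}, Lemma~\ref{lem:local}, and the definition of the topology of $T$, there is therefore a finite set $F(r,\epsilon)\subset\kappa$ with the following property. Whenever
\begin{equation}\label{eq:near}
t\vert_C=r\vert_C\qquad\textrm{and}\qquad t(u)\notin F(r,\epsilon)\textrm{ for all }u\in V\setminus C\;,
\end{equation}
the polynomials in $R_C$ have norm less than $\epsilon$ at $q^t$ and, if $p$ is semiopen, $\norm{q^t_s}>1-\epsilon$ for all $s\in S_C$.

Proof of \eqref{ex1}. For $\xi,\eta\in\kappa$ let $f(\xi,\eta)$ be the union of the sets $F(r,\epsilon)$, where $\dom r$ is a context contained in $W$ and $r(\dom r)\subset\{\xi,\eta\}$. There are finitely many such $r$, so $f(\xi,\eta)$ is finite. By Lemma~\ref{lem:free} there is $t\in T$ with domain $W$ that maps $W$ injectively into a free set for $f$. Let $C\subset W$ be a context, and let $r$ be the point with domain $C$ that agrees with $t$ on $C$. Then \eqref{eq:near} holds: for $u\in W\setminus C$ by freeness, and for $u\notin W$ because $t(u)=\infty$. So $q^t$ is as required.

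Proof of \eqref{ex2}. Now let $f(\xi,\eta)$ be the union of the sets $F(r,1/n)$, where $n\ge 1$, $\dom r$ is any context, and $r(\dom r)\subset\{\xi,\eta\}$. Its cardinality is at most $\max(|V|,\aleph_0)$, so there is an injection $t$ of $V$ into a free set for $f$. Then \eqref{eq:near} holds for every context and every $\epsilon=1/n$, and thus $q^t$ is a solution.
\end{proof}

\subsection{The realization theorem}\label{subsec:main}

\begin{theorem}\label{thm:main}
Let $\sys$ be a reduced system, $\kappa\ge\aleph_2$, and $X=X(\sys,\kappa)$. The following conditions are equivalent:
\begin{enumerate}
\item\label{m1} $\sys$ has a faithful solution in some unital C*-algebra;
\item\label{m2} $X\cong\Prim A$ for some unital C*-algebra $A$;
\item\label{m3} $\Omega(X)\cong I(A)$ for some C*-algebra $A$;
\item\label{m4} There is a semiopen surjection $\Max A\to\Omega(X)$ for some unital C*-algebra $A$.
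\end{enumerate}
\end{theorem}

\begin{proof}
The implication $\eqref{m1}\Rightarrow\eqref{m2}$ follows from Lemma~\ref{lem:amplify} and Theorem~\ref{thm:sections}, and $\eqref{m2}\Rightarrow\eqref{m3}$ is clear. Since $X$ is compact, $\eqref{m3}\Rightarrow\eqref{m4}$ follows from Lemma~\ref{lem:unital}. And $\eqref{m4}\Rightarrow\eqref{m1}$ follows from Theorem~\ref{thm:extract}\eqref{ex1} and Lemma~\ref{lem:ultra}.
\end{proof}

\section{Locales versus primitive spectra}\label{sec:locales}

Let us apply Theorem~\ref{thm:main} to the inverse problem itself.

\subsection{A locale that is not realized}

The space $X(\triangle,\kappa)$ is obtained from the cube $(\kappa\cup\{\infty\})^3$ by doubling the points that have exactly one or two infinite coordinates.

\begin{theorem}\label{thm:counter}
The compact, locally compact, sober $T_1$ space $X(\triangle,\aleph_2)$ is not the primitive spectrum of a C*-algebra. Its topology is a distributive algebraic lattice, with $\aleph_2$ compact elements, which is not isomorphic to $I(A)$ for any C*-algebra $A$.
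\end{theorem}

\begin{proof}
Combine Example~\ref{exm:triangle}, Lemma~\ref{lem:space}, and Theorem~\ref{thm:main}.
\end{proof}

\subsection{Optimality}

No smaller algebraic lattice will do. The next result is the counterpart for C*-algebras of Wehrung's theorem on regular rings~\cite{W00}. It is obtained by transfinite iteration from two known facts:
\begin{itemize}
\item Every distributive algebraic lattice with countably many compact elements is isomorphic to $I(B)$ for a separable AF algebra $B$ (see \cite{BE} and \cite[Theorem 9.1]{GoW}).
\item If $A$ is separable and exact, and $B$ is separable and nuclear, then every function $I(A)\to I(B)$ that preserves joins and the way-below relation is induced by a $*$-homomorphism $\varphi:A\to B\otimes\Otwo\otimes\mathbb K$, in the sense that it sends $J$ to the ideal that corresponds to the one generated by $\varphi(J)$ \cite[Theorem A]{Gabe}.
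\end{itemize}

\begin{theorem}\label{thm:alephone}
Every distributive algebraic lattice $L$ with at most $\aleph_1$ compact elements is isomorphic to $I(A)$ for a nuclear C*-algebra $A$.
\end{theorem}

\begin{proof}
Let $K$ be the join-semilattice of compact elements, so that $L$ is the lattice $\Id K$ of ideals of $K$. Distributivity of $\Id K$ means that whenever $c\le a\vee b$ in $K$ we have $c=a'\vee b'$ for some $a'\le a$ and $b'\le b$ in $K$. Closing countable sets under joins and under a choice of such decompositions, we write $K=K_{\omega_1}$ as the union of a continuous chain $(K_\alpha)_{\alpha<\omega_1}$ of countable subsemilattices containing $0$, with each $\Id K_\alpha$ distributive. Choose AF algebras $B_\alpha$ with $I(B_\alpha)\cong\Id K_\alpha$.

We construct a chain of nuclear C*-algebras $(A_\alpha)_{\alpha\le\omega_1}$, separable for $\alpha<\omega_1$, and isomorphisms $\theta_\alpha:I(A_\alpha)\to\Id K_\alpha$ such that
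\begin{equation}\label{eq:chain}
\theta_\alpha(J\cap A_\alpha)=\theta_\beta(J)\cap K_\alpha\qquad\bigl(\alpha<\beta,\ J\in I(A_\beta)\bigr)\;.
\end{equation}
Let $A_0=B_0$. Given $A_\alpha$, let $A_{\alpha+1}=B_{\alpha+1}\otimes\Otwo\otimes\mathbb K$, with the evident $\theta_{\alpha+1}$. The function $\Id K_\alpha\to\Id K_{\alpha+1}$ given by downward closure preserves joins and compact elements, hence also the way-below relation. So it is induced by some $\varphi:A_\alpha\to A_{\alpha+1}$. Passing to right adjoints we obtain $\theta_\alpha(\varphi^{-1}(J))=\theta_{\alpha+1}(J)\cap K_\alpha$. The case $J=0$ shows that $\varphi$ is injective, and regarding it as an inclusion we have \eqref{eq:chain}.

For a limit ordinal $\beta$ let $A_\beta$ be the completion of $\bigcup_{\alpha<\beta}A_\alpha$, which is nuclear. Its ideals correspond bijectively, via $J\mapsto(J\cap A_\alpha)_{\alpha<\beta}$, to the families of ideals that are compatible under intersection. The same is true of the ideals of $K_\beta=\bigcup_{\alpha<\beta}K_\alpha$, so \eqref{eq:chain} defines an isomorphism $\theta_\beta$. Finally take $A=A_{\omega_1}$.
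\end{proof}

\begin{corollary}
The space $X(\triangle,\kappa)$ is the primitive spectrum of a C*-algebra if and only if $\kappa\le\aleph_1$. In particular, $X(\triangle,2^{\aleph_0})$ is a primitive spectrum if and only if the continuum hypothesis holds.
\end{corollary}

\subsection{Undecidability}

Consider finitely many linear equations $\sum_{j\in E_k}x_j=c_k$ over $\ZZ_2$. An \emph{operator solution} is a family of self-adjoint unitaries $u_j$ on a nonzero Hilbert space such that, for each $k$, those with $j\in E_k$ commute and have product $(-1)^{c_k}$. By a theorem of Slofstra~\cite{Sl}, in the formulation provided by~\cite{CLS}, no algorithm decides whether given equations have an operator solution.

\begin{theorem}\label{thm:undecidable}
No algorithm decides, given a finite reduced system $\sys$, whether $X(\sys,\aleph_2)$ is the primitive spectrum of a C*-algebra.
\end{theorem}

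\begin{proof}
Given equations as above, form a system with one variable for each unknown $j$ and one for each equation $k$. Let $S_j=\ZZ_2$, and let $S_k$ be the set of functions $\alpha:E_k\to\ZZ_2$ that satisfy equation $k$. The edges are the pairs $\{k,j\}$ with $j\in E_k$, and $S_{\{k,j\}}=\{(\alpha,\alpha(j))\st\alpha\in S_k\}$. Any solution satisfies $q_{j,i}=\sum_{\alpha(j)=i}q_{k,\alpha}$ for $j\in E_k$, so $u_j=q_{j,0}-q_{j,1}$ is an operator solution. Conversely, the joint spectral projections of an operator solution solve the system.

Now a finite system has a solution if and only if one of the finitely many reduced systems obtained by shrinking the sets $S_C$ has a faithful solution. By Theorem~\ref{thm:main}, an algorithm as in the statement would therefore decide the existence of operator solutions.
\end{proof}

\section{Commutative and exact models}\label{sec:models}

By Example~\ref{exm:taut}, the spaces associated to the systems $\sys(D)\vert_W$ are always primitive spectra. In this section we examine what their topology implies about the algebras that realize them.

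\subsection{Abelian subalgebras and groupoids}

A sub-C*-algebra $B\subset A$ is \emph{regular} in the sense of~\cite{KR,HK} if the assignment $J\mapsto J\cap B$ is injective on $I(A)$ and preserves sums. If $A$ is separable and nuclear then $A\otimes\Otwo$ has a regular abelian subalgebra \cite[Theorem 6.11]{KR}. This is the necessity half of the characterization in~\cite{HK}, and it cannot be extended to nonseparable algebras:

\begin{theorem}\label{thm:groupoids}
There is a unital C*-algebra $A$, whose irreducible representations have dimension at most $3$ and whose primitive spectrum $X$ has $\aleph_2$ points, such that:
\begin{enumerate}
\item\label{g1} There is no semiopen surjection of locales $\Omega(P)\to\Omega(X)$ with $P$ locally compact Hausdorff;
\item\label{g2} No C*-algebra with primitive spectrum $X$ has a regular abelian subalgebra;
\item\label{g3} If $G$ is an \'etale groupoid with locally compact Hausdorff unit space $G_0$, the locale of invariant open subsets of $G_0$ is not isomorphic to $\Omega(X)$.
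\end{enumerate}
\end{theorem}

\begin{proof}
By the Kochen--Specker theorem~\cite{KS}, there is no function $\phi$ from the projections of $M_3(\CC)$ to $\{0,1\}$ which is additive on orthogonal pairs and satisfies $\phi(1)=1$. So, by Lemma~\ref{lem:additive}, $\sys(M_3(\CC))$ has no solution in $\CC$. Solutions in $\CC$ are the points of the compact space $\prod_vS_v$ that satisfy a closed condition for each edge. Hence, there is a finite $W$ such that $\sys=\sys(M_3(\CC))\vert_W$ has no solution in $\CC$. Let $X=X(\sys,\aleph_2)$, and let $A\subset C(T,M_3(\CC))$ be given by Theorem~\ref{thm:sections}.

Proof of \eqref{g1}. Suppose that $p$ is such a surjection. Since $X$ is sober, $p^*=\pi^{-1}$ for a continuous map $\pi:P\to X$. We have $p_!(P)=X$, and $p_!$ preserves joins, so compactness of $X$ yields a relatively compact open set $U\subset P$ with $p_!(U)=X$. Then $U\not\subset p^*(X\setminus\{x\})$ for every $x\in X$, and thus $\pi$ maps the compact Hausdorff space $\overline U$ onto $X$. Taking inverse images we obtain a surjection $\Max C(\overline U)\to\Omega(X)$. By Theorem~\ref{thm:extract}\eqref{ex1} and Lemma~\ref{lem:ultra}, $\sys$ has a solution in a commutative unital C*-algebra. Applying a character gives a solution in $\CC$, a contradiction.

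Proof of \eqref{g2} and \eqref{g3}. For any subalgebra $B$ the assignment $J\mapsto J\cap B$ preserves directed joins and all meets, so a regular subalgebra $B\cong C_0(P)$ would contradict \eqref{g1}. So would a groupoid as in \eqref{g3}, with $P=G_0$, because the inclusion of the invariant open sets into $\Omega(G_0)$ is a homomorphism of locales whose left adjoint is saturation.
\end{proof}

\subsection{Prescribed subquotients}

We shall use two classical theorems. The first, due to Bunce and Wright~\cite{BW}, says that if $M$ is a von Neumann algebra without summands of type I$_2$, then every bounded function from the projections of $M$ to a Banach space which is additive on orthogonal pairs extends to a bounded linear map on $M$. The second, due to St{\o}rmer~\cite{St}, says that for every Jordan $*$-homomorphism $\phi$ from a C*-algebra to the operators on a Hilbert space there is a projection $z$, commuting with the image, such that $z\phi$ is multiplicative and $(1-z)\phi$ is antimultiplicative. The way they are combined below is familiar from proofs of Dye's theorem.

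\begin{lemma}\label{lem:BH}
Let $H$ be an infinite dimensional Hilbert space. If $\sys(B(H))$ has a solution in a unital C*-algebra $B$, then $B$ contains a unital copy of $B(H)$.
\end{lemma}

\begin{proof}
The function $\phi$ of Lemma~\ref{lem:additive} extends to a bounded linear map $\phi:B(H)\to B$. It sends orthogonal projections to orthogonal projections, so we have $\phi(d)^*=\phi(d)$ and $\phi(d^2)=\phi(d)^2$ for all self-adjoint $d$ with finite spectrum, and by density for all self-adjoint $d$. Hence, $\phi$ is a unital Jordan $*$-homomorphism. Represent $B$ faithfully and unitally, and let $z$ be as in St{\o}rmer's theorem. Choose $2\times 2$ matrix units $e_{kl}\in B(H)$ with $e_{11}+e_{22}=1$, and let
\[
z'=\phi(e_{11})\phi(e_{12})\phi(e_{21})+\phi(e_{22})\phi(e_{21})\phi(e_{12})\;.
\]
Then $zz'=z\phi(1)=z$ and $(1-z)z'=(1-z)\phi(e_{22}e_{11}+e_{11}e_{22})=0$, so $z=z'\in B$. Writing $d^{\top}$ for the transpose with respect to an orthonormal basis, we obtain a unital $*$-homomorphism
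\[
d\mapsto z\phi(d)+(1-z)\phi(d^{\top}):B(H)\to B\;.
\]
The conclusion follows from Lemma~\ref{lem:amplify}.
\end{proof}

\begin{theorem}\label{thm:universal}
Let $D$ be any C*-algebra. There is a unital C*-algebra $A_0$, with $T_1$ primitive spectrum, such that:
\begin{enumerate}
\item\label{u1} Every unital C*-algebra $A$ with $I(A)\cong I(A_0)$ has a simple quotient that contains a copy of $D$;
\item\label{u2} No exact C*-algebra $A$, and in particular no nuclear one, satisfies $I(A)\cong I(A_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $D\subset B(H)$ with $H$ infinite dimensional, let $\kappa$ be large for $\sys=\sys(B(H))$, and let $X=X(\sys,\kappa)$. By Lemma~\ref{lem:amplify} and Theorem~\ref{thm:sections} there is a unital $A_0$ with $\Prim A_0\cong X$. If $A$ is unital and $I(A)\cong\Omega(X)$, then Theorem~\ref{thm:extract}\eqref{ex2} gives a solution of $\sys$ in a quotient $A_t$ with $\dom t=V$. This quotient is simple because $X_t$ is a singleton, and by Lemma~\ref{lem:BH} it contains $B(H)$. This proves \eqref{u1}. Since $B(H)$ is not exact, and exactness passes to quotients and subalgebras~\cite{BO}, such an $A$ cannot be exact. Then \eqref{u2} follows from Lemma~\ref{lem:unital}.
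\end{proof}

\subsection{Exactness at the critical cardinal}

The cardinal used above is big, whereas Theorem~\ref{thm:alephone} only rules out algebraic examples with at most $\aleph_1$ compact elements. The gap is closed by a negative answer to Kirchberg's embedding problem. Such an answer is announced in the preprint~\cite{OAI}, and we state it here as a hypothesis.

\begin{theorem}\label{thm:KEP}
Let $\omega$ be a free ultrafilter on $\mathbb N$, and suppose that some separable unital C*-algebra $D$ has no unital embedding into the norm ultrapower $\Otwo^\omega$. Then there is a finite reduced system $\sys$ such that $X(\sys,\aleph_2)$ is the primitive spectrum of a C*-algebra, but not of an exact one.
\end{theorem}

\begin{proof}
Let $H=\ell^2$. All the spaces $X(\sys(B(H))\vert_W,\aleph_2)$, with $W$ finite and nonempty, are primitive spectra. Suppose that each is the spectrum of an exact C*-algebra, which by Lemma~\ref{lem:unital} we may take to be unital. By Theorem~\ref{thm:extract}\eqref{ex1}, for each $W$ and $n$ there is a $(W,1/n)$-solution in a unital exact C*-algebra. The unital subalgebra that it generates is separable and exact, so it embeds unitally into $\Otwo$ \cite[Theorem 2.8]{KP}. By Lemma~\ref{lem:ultra} and Lemma~\ref{lem:BH}, some ultrapower $\Otwo^{\mathcal U}$ contains a unital copy of $B(H)$, and hence of $D$.

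Let $(d_k)$ be a dense sequence in $D$, and represent each $d_k$ by a bounded family $(d_k^\lambda)_\lambda$ in $\Otwo$. Enumerate the noncommutative $*$-polynomials with coefficients in $\mathbb Q+i\mathbb Q$, allowing constant terms. For each $n$ choose an index $\lambda_n$ such that the norms of the first $n$ polynomials at $(d_k^{\lambda_n})_k$ are within $1/n$ of their norms at $(d_k)_k$. Then $d_k\mapsto(d_k^{\lambda_n})_n$ extends to a unital embedding $D\to\Otwo^\omega$, contrary to the hypothesis.
\end{proof}

\appendix

\section{Free sets}

Let $f$ assign a subset $f(\xi,\eta)\subset\kappa$ to each pair $\xi,\eta\in\kappa$, not necessarily distinct. A set $Z\subset\kappa$ is \emph{free} for $f$ if $Z\cap f(\xi,\eta)\subset\{\xi,\eta\}$ for all $\xi,\eta\in Z$. The two results below are classical, and their proofs are included for convenience. The first is due to Hajnal and M\'at\'e~\cite{HM}, the case $n=3$ being Kuratowski's, and the second is a weak form of a theorem of Erd\H{o}s and Hajnal. See~\cite{EHMR}.

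In both proofs we enlarge $f$ so that $f(\xi,\xi)\subset f(\xi,\eta)=f(\eta,\xi)$. Then a set $Z$ with at least three elements is free provided that $\zeta\notin f(\xi,\eta)$ for all distinct $\xi,\eta,\zeta\in Z$.

\begin{lemma}\label{lem:free}
If $\kappa\ge\aleph_2$ and all the sets $f(\xi,\eta)$ are finite, there are free sets of every finite cardinality $n$.
\end{lemma}

\begin{proof}
We may assume $n\ge 3$. Choose successively sets $Y_1,\ldots,Y_n\subset\kappa$ of cardinality $\aleph_1$ such that, writing $Y_{<k}=Y_1\cup\ldots\cup Y_{k-1}$, the set $Y_k$ is disjoint from $Y_{<k}$ and from all the sets $f(\xi,\eta)$ with $\xi,\eta\in Y_{<k}$.

We pick $\xi_n,\ldots,\xi_1$ in this order. Having picked $\xi_k\in Y_k$, put $g(\eta)=f(\eta,\xi_k)$ and replace $Y_1,\ldots,Y_{k-1}$ by uncountable subsets in such a way that
\begin{equation}\label{eq:shrink}
\zeta\notin g(\eta)\qquad\textrm{for all distinct }\eta,\zeta\in Y_{<k}\;.
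\end{equation}
This is possible for the following reason. By the $\Delta$-system lemma we may assume, for each $i<k$, that $g(\eta)\cap g(\eta')$ is the same finite set for all distinct $\eta,\eta'\in Y_i$. After these finite sets are removed from $Y_{<k}$, each $\zeta\in Y_{<k}$ belongs to $g(\eta)$ for at most $k-1$ elements $\eta\in Y_{<k}$. So each element conflicts with only finitely many others in \eqref{eq:shrink}, and a recursion of length $\omega_1$ selects uncountably many elements of each $Y_i$ with no conflicts.

Now let $i<j<k$. We have $\xi_k\notin f(\xi_i,\xi_j)$ by the choice of $Y_k$, while $\xi_i\notin f(\xi_j,\xi_k)$ and $\xi_j\notin f(\xi_i,\xi_k)$ by \eqref{eq:shrink}.
\end{proof}

\begin{lemma}\label{lem:freelarge}
For each infinite cardinal $\lambda$ there is a cardinal $\kappa$ such that every $f$ whose values have cardinality at most $\lambda$ has a free set of cardinality $\lambda$.
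\end{lemma}

\begin{proof}
By the Erd\H{o}s--Rado theorem there is $\kappa$ such that every coloring of the three-element subsets of $\kappa$ with four colors has a homogeneous set $Z$ of order type $\lambda^{++}$. Color an increasing triple by the position of its first member that belongs to the value of $f$ at the other two, and by $0$ if there is no such member. For each of the three positions there is a pair $\xi,\eta\in Z$ relative to which at least $\lambda^+$ elements of $Z$ occupy that position. These cannot all belong to $f(\xi,\eta)$, so the color of $Z$ is $0$ and $Z$ is free.
\end{proof}

\end{document}
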